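\documentclass[aps,prl,onecolumn,notitlepage]{revtex4-1}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{algorithm}{Algorithm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\worm}{\mathcal{W}}
\newcommand{\mix}{t_{\mathrm{mix}}}
\newcommand{\tls}{t_{\mathrm{LS}}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\symdif}{\mathbin{\triangle}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The susceptibility controls the mixing of the Ising worm algorithm}
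\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a logarithmic Sobolev inequality for the worm algorithm of the zero-field Ising ferromagnet, valid on every finite connected graph
and at every temperature. For $n$ vertices, maximum degree $\Delta$ and susceptibility $\chi$, the constant is $\Delta^2n\chi^2$ times a
logarithm, and examples show that this cannot be improved by more than a factor of order $\log 2\chi$. It follows that on boxes in $\ZZ^d$
the algorithm mixes in $O(n\log n)$ steps at every temperature above the critical one, and in $O(n^{7/3}\log^2n)$ steps at the
three-dimensional critical point.
\end{abstract}
\maketitle

The output of a Markov-chain Monte Carlo simulation can be trusted only once the chain has forgotten its initial state. In statistical
physics the time this takes depends strongly on the temperature, so one would like convergence theorems which reflect the correlations
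actually present in the model.

For the Ising ferromagnet, several of the most efficient methods work with graphical representations. These include the
algorithms of Swendsen and Wang~\cite{SW} and of Sweeny~\cite{Sweeny}, and the \emph{worm} algorithm of Prokofiev and Svistunov
(PS)~\cite{PS}, which moves a pair of defects through the high-temperature expansion. Simulations indicate that the PS algorithm
slows down only mildly, even at criticality~\cite{DGS}.

The first rigorous analysis of the PS algorithm is due to Collevecchio, Garoni, Hyndman and Tokarev~\cite{CGHT14}. On a graph with $n$
vertices, $m$ edges and maximum degree $\Delta$, they bounded its mixing time at any fixed temperature by $O(\Delta n^6m^2)$. They later
reduced this to $O(\Delta n^4m^2)$~\cite{CGHT16}, which is the best published bound we know. For boxes in $\ZZ^d$ these estimates are
$O(n^8)$ and $O(n^6)$, however high the temperature. The same method has been applied to the random-cluster dynamics~\cite{GJ} and to
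weighted worm processes~\cite{GoldbergJerrum,TBP}. Sharper results are known for other chains: the random-cluster dynamics mixes in
$O(nm\log m)$ steps~\cite{FGZ}, and a chain which inserts and deletes whole cycles gives a nearly linear-time sampler up to the tree
uniqueness threshold~\cite{Miao}. Closest in spirit to the present work, Bauerschmidt and Dagallier~\cite{BD} bounded the logarithmic Sobolev
constant of the single-spin dynamics in terms of the susceptibility.

In this Letter we obtain such a bound for the PS algorithm. It is quadratic in the susceptibility and linear in the volume, it holds on all
finite connected graphs at all temperatures, and it is sharp up to a logarithm of the susceptibility. As a corollary, the algorithm mixes in
$O(n\log n)$ steps throughout the disordered phase on $\ZZ^d$. The estimate used in~\cite{CGHT14,CGHT16}, which multiplies the relaxation
time by the logarithm of the inverse of the smallest stationary probability, cannot give less than order $n^2$ there, because each of the two
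factors is at least of order $n$.

Let $P$ be the transition matrix of an ergodic chain which is reversible with respect to $\pi$. For $\delta\in(0,1)$, let $\mix(\delta)$ be
the first $t$ at which $P^t(A,\cdot)$ is within total variation distance $\delta$ of $\pi$ for every initial state $A$. The \emph{uniform} mixing time is
\[
t_\infty(\delta):=\min\Big\{t:\ \max_{A,B}\Big|\frac{P^t(A,B)}{\pi(B)}-1\Big|\le\delta\Big\}\ \ge\ \mix(\delta).
\]
Write $\sE(f)=\frac12\sum_{A,B}\pi(A)P(A,B)[f(A)-f(B)]^2$ and $\Ent_\pi(g)=\pi(g\log g)-\pi(g)\log\pi(g)$. The \emph{logarithmic Sobolev
time} $\tls$ is the least constant such that $\Ent_\pi(f^2)\le\tls\,\sE(f)$ for all real $f$. If the chain is lazy, then
\begin{equation}
t_\infty(\delta)\le C\,\tls\,\big[\log\log(e^e/\pi_{\min})+\log(1/\delta)\big],\qquad \pi_{\min}:=\min_A\pi(A).
\label{DSC}
\end{equation}
This follows from Theorem~3.7 of Diaconis and Saloff-Coste~\cite{DSC}, since the spectral gap is at least $2/\tls$, and since laziness makes the
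spectrum nonnegative, so that their continuous-time estimate applies. Unless stated otherwise, $C$ and $c$ denote positive absolute constants which
may change from line to line.

Now let $G=(V,E)$ be a finite connected simple graph with $n\ge2$, and put $x=\tanh\beta\in(0,1)$. For $A\subseteq E$ let
$\partial A$ be the set of vertices of odd degree in $A$, and let $\lambda(A)=x^{|A|}$; we regard $\lambda$ as a measure on edge sets. For
$U\subseteq E$ and $u,v\in V$ define
\[
\C_{uv}(U):=\{A\subseteq U:\partial A=\{u\}\symdif\{v\}\},\quad \C_0(U):=\C_{uu}(U),\quad Z(U):=\lambda(\C_0(U)),\quad
S^U_{uv}:=\frac{\lambda(\C_{uv}(U))}{Z(U)}.
\]
We omit $U$ when $U=E$. By the high-temperature expansion, $S^U_{uv}$ is the Ising correlation $\langle\sigma_u\sigma_v\rangle$ on $(V,U)$, so
Griffiths' inequality~\cite{Griffiths} gives
\begin{equation}
0\le S^{U'}_{uv}\le S^U_{uv}\le1\qquad\text{for }U'\subseteq U.
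\label{Griffiths}
\end{equation}
The maximal and mean susceptibilities are
\[
\chi:=\max_u\sum_vS_{uv},\qquad\bar\chi:=\frac1n\sum_{u,v}S_{uv},\qquad 1\le\bar\chi\le\chi\le n.
\]
By~\eqref{Griffiths}, neighbours $u,v$ satisfy $S_{uv}\ge x$, and hence $\Delta\le\chi/x$.

The state space of the PS algorithm is $\worm=\bigcup_{u,v}\C_{uv}$. A state in $\C_0$ has stationary probability
$\pi(A)=n\lambda(A)/(nZ\bar\chi)$, and any other state has $\pi(A)=2\lambda(A)/(nZ\bar\chi)$. We write $\mu=\pi(\,\cdot\mid\C_0)$, and $d(u)$ for the degree of $u$
in $G$. We study the same lazy chain as~\cite{CGHT14}.

\begin{algorithm}[PS algorithm]
In state $A$, draw $u$ uniformly from $\partial A$, or from $V$ if $\partial A=\emptyset$, and draw a uniform neighbour $v$ of $u$. Put
$A'=A\symdif\{uv\}$. Move to $A'$ with probability $\frac12\min\{1,r\lambda(A')/\lambda(A)\}$, where $r=d(u)/d(v)$ if neither $A$ nor $A'$
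lies in $\C_0$, and $r=1$ otherwise.
\end{algorithm}

Our main result is the following.

\begin{theorem}\label{main}
For every finite connected graph with $n\ge2$ vertices, every $x\in(0,1)$ and every $\delta\in(0,1)$, the PS algorithm satisfies
\[
\tls\le C\Delta^2n\chi^2\log\frac{2\chi}{x},\qquad
\mix(\delta)\le t_\infty(\delta)\le C\Delta^2n\chi^2\log\Big(\frac{2\chi}{x}\Big)\log\Big(\frac{n\log(4/x)}{\delta}\Big).
\]
\end{theorem}

\noindent Even the trivial estimate $\chi\le n$ gives a mixing time of order $\Delta^2n^3$, up to logarithms. None of the three powers in the
theorem can be lowered.

\begin{theorem}\label{sharp}
Let $q\ge1$ and $k\ge2$ be integers, and let $x=(1-1/k)/q$. For every $n\ge4(1+q+\dots+q^{k+1})$ there is a connected graph on $n$ vertices
with $\Delta\le q+3$ and $\chi\le9k$, for which $\tls$ and $t_\infty(1/4)$ are both at least $c\,q^2nk^2\log(2/x)$.
\end{theorem}

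\noindent On these graphs the upper and lower bounds for $\tls$ differ by a factor $O(\log 2k)$. Taking $q=1$ covers all
susceptibilities up to order $n$ at bounded degree.

We turn to the proof of Theorem~\ref{main}. We first couple states with two defects to states with none, at a cost governed by $\chi$. Routing
flow only between coupled states is an idea of Chen, Feng, Ju, Miao, Yin and Zhang~\cite{CFJMYZ}, and Chen, Vigoda and Yang~\cite{CVY} coupled
near-perfect to perfect matchings by switching a single path. We then decompose the entropy of $\mu$ by revealing edges one at a time, as
in the martingale method~\cite{LuYau} and in~\cite{CFJMYZ}. Conditioning on arbitrary edges would create many defects and destroy~\eqref{Griffiths}, so
we reveal edges along trails, as in Aizenman's backbone expansion~\cite{Aizenman}. The main new difficulty is that a single step of this
exploration can have exponentially small conditional probability. We overcome it by transferring the entropy of such a step to later steps
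of the same trail.

Two standard facts will be used repeatedly. The first is Rothaus' lemma~\cite[Lemma~5.1.4]{BGL}: for any probability measure $\nu$ on a finite
set, any real function $g$ and any $t\in\mathbb R$,
\begin{equation}
\Ent_\nu(g^2)\le\Ent_\nu\big((g-t)^2\big)+2\nu\big((g-t)^2\big).
\label{Rothaus}
\end{equation}
The second is the triangle inequality in $L^2$: if $g_1,g_2$ have root mean squares $\bar g_1,\bar g_2$ with respect to a measure $\nu$ of total mass
$w$, then
\begin{equation}
w\,(\bar g_1-\bar g_2)^2\le\int(g_1-g_2)^2\,d\nu.
\label{rms}
\end{equation}

It is convenient to organize the Dirichlet form according to which defect stays fixed. For a function $\varphi$ on $\bigcup_z\C_{uz}(U)$, put
\[
\sD^U_{uz}(\varphi):=\sum_{A\in\C_{uz}(U)}\ \sum_{e\in A:\,z\in e}\lambda(A)\,[\varphi(A)-\varphi(A\setminus e)]^2 .
\]
Fix $f:\worm\to\mathbb R$ and let $\sD=\sum_{u,z}\sD_{uz}(f)$. A summand of $\sD$ is determined by $(u,A,e)$, and we call it the
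\emph{term} $(u,A,e)$. Each pair $(A,e)$ belongs to at most two terms. For such a pair, the definition of the algorithm gives
$\pi(A)P(A,A\setminus e)\ge\lambda(A)/(2\Delta nZ\bar\chi)$. Therefore
\begin{equation}
\sD\le4\Delta nZ\bar\chi\,\sE(f).
\label{DE}
\end{equation}

The coupling is built from the switching lemma for random currents~\cite{GHS,Aizenman}, in the following form. Fix $U\subseteq E$, and give a
triple $(I,J,H)$ with $I\cup J\subseteq H\subseteq U$ the weight
\[
\omega(I,J,H):=\lambda(I)\lambda(J)\,x^{2|H\setminus(I\cup J)|}(1-x^2)^{|U\setminus H|}
=x^{|I\symdif J|}\,x^{2|H\setminus(I\symdif J)|}(1-x^2)^{|U\setminus H|}.
\]
The first expression shows that $\sum_H\omega(I,J,H)=\lambda(I)\lambda(J)$. The second shows that $\omega$ is unchanged when $(I,J)$ is replaced by
$(I\symdif\gamma,J\symdif\gamma)$ with $\gamma\subseteq H$. We call this replacement \emph{switching} along $\gamma$. If $\gamma$ is chosen as a function of $H$, then switching is an involution.

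For $B\in\C_{vz}(U)$ let $K(B)$ be the vertex set of the component of $z$ in $(V,B)$; it contains $v$. The next estimate is essentially
Proposition~A.3 of Aizenman and Duminil-Copin~\cite{ADC}, and we include the argument for general graphs. Here $S^3$ is the cube of the matrix $S=(S_{uv})$.

\begin{lemma}\label{moment}
For all $U\subseteq E$ and $v,z\in V$, we have $\sum_{B\in\C_{vz}(U)}\lambda(B)|K(B)|^2\le2Z(U)\,(S^3)_{vz}$.
\end{lemma}

\begin{proof}
Within this proof $S$ stands for $S^U$, which suffices by~\eqref{Griffiths}. Let $\WW_{pq,rs}$ be the measure $\omega/Z(U)^2$ on triples with
$I\in\C_{pq}(U)$ and $J\in\C_{rs}(U)$; a subscript $0$ denotes $\C_0(U)$. Its total mass is $S_{pq}S_{rs}$. Write $\conn$ for connection in
$H$, and $\EE$ for expectation under the probability measure $\WW_{0,0}$. Fix $a,b\in V$. Switching along a path from $z$ to $a$ gives
\[
\frac{1}{Z(U)}\sum_{B\in\C_{vz}(U)}\lambda(B)\one[a,b\in K(B)]\le\WW_{vz,0}(z\conn a,\ z\conn b)=\WW_{va,za}(a\conn b).
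\]
Let $U'$ consist of the edges of $U$ which do not meet the $H$-component of $b$. Put $\alpha=\one[a\not\conn b]\,S^{U'}_{va}$ and
$\alpha'=\one[a\not\conn b]\,S^{U'}_{za}$. Since $\omega$ is a product over edges, conditioning on that component gives
\[
\WW_{va,za}(a\not\conn b)=\EE\,\alpha\alpha',\qquad\WW_{va,0}(a\not\conn b)=\EE\,\alpha,\qquad\WW_{0,za}(a\not\conn b)=\EE\,\alpha'.
\]
By~\eqref{Griffiths} we have $(S_{va}-\alpha)(S_{za}-\alpha')\ge0$. Taking expectations, and then switching along a path from $a$ to $b$,
\[
\WW_{va,za}(a\conn b)\le S_{za}\WW_{va,0}(a\conn b)+S_{va}\WW_{0,za}(a\conn b)=S_{vb}S_{ba}S_{az}+S_{va}S_{ab}S_{bz}.
\]
Now sum over $a$ and $b$.
\end{proof}

Define the symmetric matrix $\Theta=S+2\chi^{-2}S^3$. The entries of $S$ are at most $1$ and its row sums are at most $\chi$, so
\begin{equation}
\Theta_{vz}\le3,\qquad\sum_v\Theta_{vz}\le3\chi.
\label{Theta}
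\end{equation}

\begin{lemma}\label{transport}
For all $U\subseteq E$ and $u,v\in V$ there is a measure $\Pi^U_{uv}$ on $\C_{uv}(U)\times\C_0(U)$, with marginals $\lambda$ and
$S^U_{uv}\lambda$, such that every function $\varphi$ on $\bigcup_z\C_{uz}(U)$ satisfies
\[
\int[\varphi(I)-\varphi(J)]^2\,d\Pi^U_{uv}(I,J)\le2\chi\sum_z\Theta_{vz}\,\sD^U_{uz}(\varphi).
\]
\end{lemma}

\begin{proof}
Give the triples $(I,J,H)$ with $I\in\C_{uv}(U)$ and $J\in\C_0(U)$ the weight $\omega/Z(U)$. Since $I\subseteq H$, the vertices $u$ and $v$ are
connected in $H$. Choose a shortest path $v=z_0,z_1,\dots,z_k=u$ in $H$, by a rule depending only on $H$, and let $e_j=z_{j-1}z_j$. Let
$(I_j,J_j)\in\C_{uz_j}(U)\times\C_{vz_j}(U)$ result from switching along $e_1,\dots,e_j$. Define $\Pi^U_{uv}$ as the image of our weights under
$(I,J,H)\mapsto(I,I_k)$. Its first marginal is $\lambda$. Switching along the whole path is a weight-preserving bijection onto the triples with first
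two entries in $\C_0(U)\times\C_{uv}(U)$, so its second marginal is $S^U_{uv}\lambda$.

Because $\sum_{j\ge1}(1+j^2/\chi^2)^{-1}\le2\chi$, the Cauchy--Schwarz inequality gives
\[
[\varphi(I)-\varphi(I_k)]^2\le2\chi\sum_{j=1}^k(1+j^2/\chi^2)\,[\varphi(I_j)-\varphi(I_{j-1})]^2.
\]
For each $j$, let $i\in\{j-1,j\}$ be the index for which $e_j\in I_i$, and put $(z,A,e,B)=(z_i,I_i,e_j,J_i)$. The $j$th squared difference is then
$[\varphi(A)-\varphi(A\setminus e)]^2$. The distance from $v$ to $z$ in $H$ equals $i$, and $B\subseteq H$ joins $v$ to $z$. Hence
$j\le i+1\le|K(B)|$. The map $(I,J,H,j)\mapsto(z,A,e,B,H)$ is injective, since $H$ determines the path, and $\omega(I,J,H)=\omega(A,B,H)$. Summing
over $H$, the total coefficient of $\lambda(A)[\varphi(A)-\varphi(A\setminus e)]^2$ for given $(z,A,e)$ is therefore at most
\[
\frac{2\chi}{Z(U)}\sum_{B\in\C_{vz}(U)}\lambda(B)\big(1+|K(B)|^2/\chi^2\big)\le2\chi\,\Theta_{vz},
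\]
by Lemma~\ref{moment}.
\end{proof}

We next describe the exploration, as a binary tree. Order the vertices and edges of $G$. A node $\tau$ of the tree has a set $U$ of unrevealed
edges, a set $R\subseteq E\setminus U$ of edges revealed to be occupied, an \emph{anchor} $a$ and a \emph{head} $b$, with
$\partial R=\{a\}\symdif\{b\}$. We add the subscript $\tau$ when needed. The node is \emph{closed} if $\partial R=\emptyset$ and \emph{open}
otherwise. The root has $U=E$ and $R=\emptyset$.
\begin{itemize}
\item At a closed node, let $e$ be the first edge of $U$, and let $a=b$ be its first endpoint.
\item At an open node, let $e$ be the first edge of $U$ incident to $b$.
\end{itemize}
If there is no such edge, then $\tau$ is a leaf (with $a=b$ arbitrary if it is closed). Otherwise $\tau$ \emph{reveals} $e=bb'$. Its children
$\tau0$ and $\tau1$ both have unrevealed set $U\setminus e$, and their occupied sets are $R$ and $R\cup e$. An open child keeps the anchor $a$, and
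its head is $b$ for $\tau0$ and $b'$ for $\tau1$. We write $\sigma^-$ for the parent of $\sigma$.

An edge set $A$ \emph{passes through} $\tau$ if $A\setminus U_\tau=R_\tau$. The nodes through which $A$ passes form one branch of the tree, and
no edge is revealed twice along a branch. To each node we attach two nonoverlapping or identical families of states,
\[
\sX(\tau):=\{R\cup I:I\in\C_{ab}(U)\}\subseteq\C_0,\qquad\sY(\tau):=\{R\cup J:J\in\C_0(U)\}\subseteq\C_{ab}.
\]
The first consists of all the even subgraphs passing through $\tau$. In the second, the trail being explored is left unfinished. Let
$w(\tau)=\lambda(\sX(\tau))$ and $\hat w(\tau)=\lambda(\sY(\tau))>0$. Let $F(\tau)$ and $\hat F(\tau)$ be the root mean squares of $f$ on $\sX(\tau)$ and
$\sY(\tau)$, with respect to $\lambda$. We define $F$ only at \emph{live} nodes, meaning those with $w(\tau)>0$. The live leaves are closed,
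and they correspond bijectively to the elements of $\C_0$. For a live node put
\[
L(\tau):=\log\frac{\hat w(\tau)}{w(\tau)}=-\log S^U_{ab}\ge0.
\]
At closed nodes $\sX=\sY$, so that $L=0$ and $F=\hat F$.

If $\tau$ reveals $e=bb'$, then $\hat w(\tau1)=x\hat w(\tau0)$, and we have the disjoint union
\begin{equation}
\sY(\tau)=\sY(\tau0)\cup\{R\cup e\cup I:I\in\C_{bb'}(U\setminus e)\}.
\label{split}
\end{equation}
The second part has weight $xS^{U\setminus e}_{bb'}\hat w(\tau0)\le\hat w(\tau0)$. Thus every non-root node satisfies
$\frac x2\hat w(\sigma^-)\le\hat w(\sigma)\le\hat w(\sigma^-)$. With $\theta:=\log(2/x)$, it follows for live $\sigma$ that
\begin{equation}
0\le\log\frac{w(\sigma^-)}{w(\sigma)}\le\theta+L(\sigma)-L(\sigma^-).
\label{step}
\end{equation}
In particular $L$ can decrease by at most $\theta$ in one step, although it can increase by an amount of order $n$.

\begin{lemma}\label{energies}
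We have
\begin{align*}
X_0&:=\sum_{\tau\ \mathrm{live}}w(\tau)\,[F(\tau)-\hat F(\tau)]^2\le6\Delta\chi\,\sD,\\
X_1&:=\sum_{\tau\ \mathrm{not\ a\ leaf}}\hat w(\tau1)\,[\hat F(\tau1)-\hat F(\tau0)]^2\le\sD,\\
X_2&:=\sum_{\sigma\ne\mathrm{root}}\hat w(\sigma)\,[\hat F(\sigma)-\hat F(\sigma^-)]^2\le44\Delta\chi^2\,\sD.
\end{align*}
\end{lemma}

\begin{proof}
In each case we couple two families, apply~\eqref{rms}, and count how often a given term of $\sD$ is used. We write $\varphi=f(R\cup\cdot)$.

Only open nodes contribute to $X_0$. For such a node, couple $\sX(\tau)$ to $\sY(\tau)$ by $\lambda(R)\Pi^U_{ab}$. By Lemma~\ref{transport}
and~\eqref{Theta}, its contribution is at most $6\chi\lambda(R)\sum_z\sD^U_{az}(\varphi)$. If $A\in\C_{az}(U)$ then $R\cup A\in\C_{bz}$, so this is
$6\chi$ times a sum of distinct terms $(b,R\cup A,e')$. A given term arises only from live open nodes with head $b$ on the branch of $R\cup A$.
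These reveal distinct edges at $b$, so there are at most $\Delta$ of them.

For $X_1$, pair $R\cup e\cup J$ with $R\cup J$, for $J\in\C_0(U\setminus e)$. The contribution of $\tau$ is at most the sum of the terms
$(a,R\cup e\cup J,e)$. Each term determines $\tau$, as the node on its branch which reveals $e$.

For $X_2$, first consider $Y:=\sum_{\tau\text{ not a leaf}}\hat w(\tau)[\hat F(\tau)-\hat F(\tau0)]^2$. Couple $\sY(\tau)$ to $\sY(\tau0)$ by using the identity on the first part
of~\eqref{split}, and $x\lambda(R)\Pi^{U\setminus e}_{bb'}$ on the second. Passing through the intermediate state $R\cup I$, the contribution of
$\tau$ to $Y$ is at most
\[
2\sum_{I\in\C_{bb'}(U\setminus e)}\lambda(R\cup e\cup I)\,[f(R\cup e\cup I)-f(R\cup I)]^2
+4\chi\,\lambda(R)\sum_z\Theta_{b'z}\,\sD^{U\setminus e}_{bz}(\varphi).
\]
The first sum consists of terms $(a,R\cup e\cup I,e)$, each of which determines $\tau$. These contribute at most $2\sD$ in total. The second consists of
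terms $(a,R\cup A,e')$ with $R\cup A\in\C_{az}$, each with coefficient $4\chi\Theta_{b'z}$. Along the branch of $R\cup A$, any vertex plays
the role of $b'$ at most $\Delta$ times. By~\eqref{Theta}, the total coefficient of such a term is at most $12\Delta\chi^2$. Hence
$Y\le14\Delta\chi^2\sD$. Finally $X_2\le3Y+2X_1$, since $\hat w(\tau0),\hat w(\tau1)\le\hat w(\tau)$.
\end{proof}

We can now bound the entropy on the even subgraphs.

\begin{lemma}\label{restricted}
Every $f:\worm\to\mathbb R$ satisfies $\Ent_\mu(f^2)\le C\Delta^2n\chi\bar\chi\log(2\chi/x)\,\sE(f)$.
\end{lemma}

\begin{proof}
All nodes summed over in this proof are live. By the chain rule for entropy, $Z\Ent_\mu(f^2)$ is the sum over non-leaf nodes $\tau$ of
$w(\tau)\Ent_p(F^2)$, where $p$ is the distribution $p_\sigma=w(\sigma)/w(\tau)$ on the live children of $\tau$. Apply~\eqref{Rothaus} with $t=\hat
F(\tau0)$, and use $\Ent_p(g^2)\le\sum_\sigma p_\sigma g(\sigma)^2\log(1/p_\sigma)$. Together with~\eqref{step} this gives
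\[
Z\Ent_\mu(f^2)\le\sum_{\sigma\ne\mathrm{root}}w(\sigma)\big[2+\theta+(L(\sigma)-L(\sigma^-))_+\big]\,[F(\sigma)-\hat F(\sigma^-0)]^2.
\]
Bound the square by $2[F(\sigma)-\hat F(\sigma)]^2+2[\hat F(\sigma)-\hat F(\sigma^-0)]^2$. For the second piece, which vanishes unless $\sigma=\sigma^-1$, use
$w(2+\theta+L)=\hat w\,e^{-L}(2+\theta+L)\le(3+\theta)\hat w$. We obtain
\begin{equation}
Z\Ent_\mu(f^2)\le2(2+\theta)X_0+2(3+\theta)X_1+2\int_0^\infty M^\uparrow(\ell)\,d\ell.
\label{chain}
\end{equation}
Here $M^\uparrow(\ell)$ is the sum of $w(\sigma)[F(\sigma)-\hat F(\sigma)]^2$ over the \emph{upcrossings} of level $\ell$, that is, the nodes with
$L(\sigma^-)<\ell\le L(\sigma)$. Let $M^\downarrow(\ell)$ be the same sum over the \emph{downcrossings}, for which $L(\sigma)<\ell\le L(\sigma^-)$.
Clearly $M^\uparrow(\ell)\le X_0$. Since $L$ decreases by at most $\theta$ per step, we also have $\int_0^\infty M^\downarrow(\ell)\,d\ell\le\theta X_0$. We claim
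that for every $\ell>0$,
\begin{equation}
M^\uparrow(\ell)\le2M^\downarrow(\ell)+\frac{16\Delta^2\chi^2}{x}\,e^{-\ell}X_2.
\label{crossing}
\end{equation}

To see this, fix an upcrossing $\sigma$. Let $\sT$ be the set of live proper descendants $\tau$ of $\sigma$ such that $L\ge\ell$ at every node strictly
between $\sigma$ and $\tau$. Let $\sR=\{\tau\in\sT:L(\tau)<\ell\}$. The nodes of $\sR$ are downcrossings and have no descendants in $\sT$. The other
nodes of $\sT$ are open, with the same anchor $a$ as $\sigma$. Since $L=0$ at live leaves, the sets $\sX(\tau)$ with $\tau\in\sR$ partition
$\sX(\sigma)$. Put $g=\hat F-\hat F(\sigma)$. For $\tau\in\sR$ we have $L(\tau)\ge\ell-\theta$, that is, $w(\tau)\le(2/x)e^{-\ell}\hat w(\tau)$.
So~\eqref{rms} gives
\begin{align}
w(\sigma)[F(\sigma)-\hat F(\sigma)]^2&\le\sum_{\tau\in\sR}w(\tau)[F(\tau)-\hat F(\sigma)]^2\nonumber\\
&\le2\sum_{\tau\in\sR}w(\tau)[F(\tau)-\hat F(\tau)]^2+\frac4x\,e^{-\ell}\sum_{\tau\in\sT}\hat w(\tau)g(\tau)^2.
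\label{defer}
\end{align}

We control the last sum by a Hardy inequality. For $\tau\in\sT$, let $W(\tau)$ be the sum of $\hat w(\tau')$ over those $\tau'\in\sT$ which equal or descend from
$\tau$. Then
\begin{equation}
W(\tau)\le\Delta\chi\,\hat w(\tau).
\label{tail}
\end{equation}
This is trivial for $\tau\in\sR$. Otherwise, every $A\in\sY(\tau')$ has the form $R_\tau\cup I$ with $I\in\C_{b_\tau v}(U_\tau)$, where
$\partial A=\{a\}\symdif\{v\}$. A given $A$ can belong to $\sY(\tau')$ only if $\tau'$ is on its branch and $\partial R_{\tau'}=\partial A$. If
$v\ne a$, such nodes have head $v$ and reveal distinct edges at $v$, so there are at most $\Delta$ of them. If $v=a$, they are closed, and a branch contains
at most one closed node of $\sT$. Thus $W(\tau)\le\Delta\,\hat w(\tau)\sum_vS^{U_\tau}_{b_\tau v}$, and~\eqref{tail} follows
from~\eqref{Griffiths}. Telescoping $g^2$ from $g(\sigma)=0$, and using $s^2-t^2\le2|s|\,|s-t|$, we find
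\[
\sum_{\tau\in\sT}\hat w(\tau)g(\tau)^2=\sum_{\tau\in\sT}W(\tau)\,[g(\tau)^2-g(\tau^-)^2]
\le2\Delta\chi\sum_{\tau\in\sT}\hat w(\tau)\,|g(\tau)|\,|g(\tau)-g(\tau^-)|.
\]
By Cauchy--Schwarz, the left side is at most $4\Delta^2\chi^2\sum_{\tau\in\sT}\hat w(\tau)[\hat F(\tau)-\hat F(\tau^-)]^2$. Different upcrossings of
level $\ell$ have disjoint sets $\sT$, because $\sigma$ is the last upcrossing strictly preceding any node of its set. Summing~\eqref{defer} over
$\sigma$ therefore proves~\eqref{crossing}.

Now take $\ell_0=\log(\Delta^2\chi^3/x)$. Since $\Delta\le\chi/x$, we have $0<\ell_0\le5\log(2\chi/x)$. Using $M^\uparrow\le X_0$ below $\ell_0$
and~\eqref{crossing} above it,
\[
\int_0^\infty M^\uparrow(\ell)\,d\ell\le(\ell_0+2\theta)X_0+16X_2/\chi.
\]
Lemma~\ref{energies} and~\eqref{chain} give $Z\Ent_\mu(f^2)\le C\Delta\chi\log(2\chi/x)\,\sD$, and~\eqref{DE} completes the proof.
\end{proof}

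It remains to pass from $\mu$ to $\pi$. Let $(I,J)$ have law $(nZ\bar\chi)^{-1}\sum_{u,v}\Pi^E_{uv}$, where the sum is over ordered pairs. Then $I$
has law $\pi$ and $J$ has law $\mu$. Lemma~\ref{transport}, \eqref{Theta} and~\eqref{DE} give
\begin{equation}
\EE\,[f(I)-f(J)]^2\le\frac{6\chi^2\,\sD}{nZ\bar\chi}\le24\Delta\chi^2\,\sE(f).
\label{open}
\end{equation}
Assume $f$ is not constant, and put $f_0=f-\mu(f)$ and $\psi=\log\big(1+f_0^2/\pi(f_0^2)\big)$. Then $\EE\,e^{\psi(I)}=2$. Since
$\pi_{\min}\ge n^{-2}(x/2)^m$ and $n\le m+1$, we also have $0\le\psi\le\log(1+1/\pi_{\min})\le Cm\theta$. By~\eqref{Rothaus},
\[
\Ent_\pi(f^2)\le\EE\big[f_0(I)^2(2+\psi(I))\big]\le Cm\theta\,\EE\,[f(I)-f(J)]^2+2\,\EE\big[f_0(J)^2(2+\psi(I))\big].
\]
The variational inequality $\EE[YT]\le\Ent(Y)+\EE[Y]\log\EE\,e^T$, valid for $Y\ge0$, bounds the last expectation by
$\Ent_\mu(f_0^2)+(2+\log2)\Var_\mu(f)$. Lemma~\ref{restricted} bounds the first of these quantities. Applied to $1+\epsilon f$ with $\epsilon\to0$, it
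also bounds the second. Combining this with~\eqref{open},
\[
\tls\le C\Delta m\chi^2\log\frac2x+C\Delta^2n\chi\bar\chi\log\frac{2\chi}{x}.
\]
As $m\le\Delta n$ and $\bar\chi\le\chi$, this is the first assertion of Theorem~\ref{main}. The second follows from~\eqref{DSC} and the bound on
$\pi_{\min}$.

We next prove Theorem~\ref{sharp}. The idea is to hold both defects in one part of the graph, while a distant part remains frozen in an unlikely
state. Let $T$ consist of two complete $q$-ary trees of depth $k+1$, whose roots are joined by an edge. Let $s$ be the largest odd integer not
exceeding $\max(3,q/2)$, so that $s\ge q/6$. Form $N=\lfloor(n-|V(T)|)/s\rfloor\ge n/(4s)$ disjoint cliques of size $s$. Run a path from a leaf of
$T$ through one vertex of each clique, and then through any remaining vertices. The resulting graph has $\Delta\le q+3$.

Correlations factorize across cut vertices, and are bounded by the sum of $x^{|\gamma|}$ over paths $\gamma$. The sum of the correlations of a vertex
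with all of $T$ is thus at most $1+(q+1)x/(1-qx)\le1+2k$. Within one clique the corresponding sum is at most $3$, since either $s=3$ or $sx\le1/2$. The
part outside $T$ therefore contributes at most $6/(1-x)\le6k$, and so $\chi\le9k$.

Let $\sA$ be the set of states consisting of all the clique edges, together with a path in $T$ from a vertex of depth $i\le k$ in the first tree to a
vertex of depth $j\le k$ in the second. Define $f=\min(i,k-i)\min(j,k-j)$ on $\sA$, and $f=0$ elsewhere. The states with given $(i,j)$ have total
probability $p\,(qx)^{i+j}\in[p/16,p]$, for some $p$ independent of $(i,j)$. Hence $\pi(f^2)\ge cpk^6$. A transition which changes $f$ joins two
states of $\sA$ and changes $f$ by at most $k$. In one direction it deletes one of the two end edges of the path, and this has probability at most $1/q$. Hence
$\sE(f)\le Cpk^4/q$, and
\[
\eta:=\sE(f)/\pi(f^2)\le C/(qk^2).
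\]
Also $\eta\le1/2$, since $f\ge0$ and $P$ is lazy. A clique has $2^{\binom{s-1}2}$ even subgraphs. Among them the full one is the least likely, and its weight relative to the
empty one is $x^{\binom s2}$. Therefore
\[
\pi(\sA)\le\min\Big\{2^{-\binom{s-1}2},x^{\binom s2}\Big\}^N,\qquad\text{so}\qquad\log\frac1{\pi(\sA)}\ge\max\Big\{\log2,\ c\,qn\log\frac2x\Big\}.
\]
As $f$ is supported on $\sA$, we have $\Ent_\pi(f^2)\ge\pi(f^2)\log(1/\pi(\sA))$, which gives the bound on $\tls$. For $t=t_\infty(1/4)$, Jensen's
inequality applied to the nonnegative spectrum of $P$, followed by Cauchy--Schwarz, gives
\[
(1-\eta)^t\,\pi(f^2)\le\pi(f\,P^tf)\le\tfrac54\,\pi(f)^2\le\tfrac54\,\pi(\sA)\,\pi(f^2).
\]
Thus $t\ge c\,\eta^{-1}\log(1/\pi(\sA))$, and Theorem~\ref{sharp} is proved.

We now apply Theorem~\ref{main} to lattices. Let $\beta_c$ denote the critical inverse temperature on $\ZZ^d$.

\begin{corollary}\label{boxes}
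Fix $d\ge2$ and $\beta>0$, and let $G$ be the box $\{1,\dots,L\}^d$ with free boundary conditions, so that $n=L^d$. With constants depending on $d$ and $\beta$:
\begin{enumerate}
\item if $\beta<\beta_c$, then $\mix(1/4)=O(n\log n)$ and $t_\infty(1/4)=\Theta(n\log n)$;
\item if $\beta=\beta_c$, then $\mix(1/4)=O(n^{11/4}\log^2n)$ for $d=2$, and $\mix(1/4)=O(n^{1+4/d}\log^2n)$ for $d\ge3$.
\end{enumerate}
\end{corollary}

\begin{proof}
By~\eqref{Griffiths}, correlations in the box are at most those in $\ZZ^d$. The latter are summable for $\beta<\beta_c$~\cite{ABF}, so $\chi=O(1)$.
At $\beta_c$ they are $O(|u-v|^{-1/4})$ for $d=2$~\cite{McCoyWu}, and $O(|u-v|^{2-d})$ for $d\ge3$ by the infrared bound~\cite{FSS,ADC}. This gives
$\chi=O(L^{7/4})$ and $\chi=O(L^2)$ respectively. The upper bounds now follow from Theorem~\ref{main}.

For the lower bound, choose $k=\Theta(n)$ edge-disjoint unit squares and an edge $e_i$ in each, and consider $f(A)=\sum_ic_i\one[e_i\in A]$. Conditioned on the
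orbit of $A$ under flips of these squares, the indicators are independent, each with variance at least $x^4/4$. So
$\Var_\pi(f)\ge(x^4/4)\sum_ic_i^2$. In stationarity the algorithm selects a given vertex $u$ with probability $\sum_vS_{uv}/(n\bar\chi)\le\chi/n$, and so
$\sE(f)\le(\chi/n)\sum_ic_i^2$. By the min-max principle, $P$ has $k$ nontrivial eigenvalues which are at least $1-4\chi/(x^4n)$. At
$t=t_\infty(1/4)$ and for large $n$, it follows that
\[
\tfrac14\ge\sum_A\pi(A)\Big[\frac{P^t(A,A)}{\pi(A)}-1\Big]=\operatorname{tr}P^t-1\ge k\Big(1-\frac{4\chi}{x^4n}\Big)^t,
\]
which forces $t=\Omega(n\log n)$.
\end{proof}

The approximation schemes of~\cite{CGHT14} for the susceptibility and the two-point function use the chain only through a bound on $\mix$.
Theorem~\ref{main} can be substituted directly for that bound, and their running times decrease accordingly.

We close by noting what is not settled here. A factor $\log2\chi$ separates Theorems~\ref{main} and~\ref{sharp}, and we do not know whether it can
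be removed. Our matching lower bounds concern $\tls$ and $t_\infty$. In total variation, the eigenvalue estimate above gives only $\Omega(n)$ for
$\beta<\beta_c$. Finally, Theorem~\ref{sharp} is a worst-case statement. We do not expect the critical exponents in Corollary~\ref{boxes} to be the
true ones, and in the ordered phase Theorem~\ref{main} gives only $O(n^3\log^2n)$ on boxes. Determining the critical behaviour in three dimensions,
a problem raised in~\cite{CGHT14}, remains open.

\end{document}
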